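\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\def\e{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\begin{document}
\title[Subdiffusion in the critical Aubry--Andr\'e chain]{Subdiffusive Current in the
Boundary-Driven Critical Aubry--Andr\'e Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the steady current through a critical Aubry--Andr\'e (almost Mathieu) chain of
length $n$ whose ends are coupled to particle reservoirs. For every frequency of bounded
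type, we prove that the phase-averaged current is $O(n^{-1-\sigma})$ for some $\sigma>0$.
Thus Ohm's law fails and the open chain is subdiffusive, as was found numerically in 2017.

A bound of the same form holds for individual phases outside a set of Hausdorff dimension
less than one. For all phases, the current lies between a negative power of $n$ and a
multiple of $n^{-1}\log n$.

The proof assigns a point of the hyperbolic plane to each block of sites. We show that these
points escape to infinity at linear speed when a block is repeatedly subdivided.
\end{abstract}

\maketitle

\section{Introduction}

When the ends of a quantum chain are attached to reservoirs of different densities, a steady
current flows through it. Transport is classified by the dependence of this current on the
length $n$ of the chain. If the current behaves like $n^{-\nu}$, one speaks of ballistic
transport for $\nu=0$, of diffusion or Ohm's law for $\nu=1$, and of subdiffusion for $\nu>1$;
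see the review \cite{LPS}. A scaling argument suggests that $\nu=1/\beta-1$ if wavepackets in
the isolated chain spread like $t^\beta$.

For independent particles in one dimension, the qualitative question is understood. Bruneau,
Jak\v{s}i\'c, Last, and Pillet showed that the Landauer--B\"uttiker current through long
samples tends to zero precisely when the half-line operator has no absolutely continuous
spectrum in the relevant energy window \cite{BJLP}. Their theorem gives no rate. The rate is of
particular interest at a metal-insulator transition, and the basic example of such a transition
is the critical Aubry--Andr\'e chain, also called the Harper model or the critical almost
Mathieu operator.

The known rigorous results on this model all point to the exponent $\nu=1$. Last proved that
the bands of a periodic approximant of period $q$ have total length $O(1/q)$ \cite{La}.
Becker, Jitomirskaya, and Krasovsky found covers of the spectrum with the same property at
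every irrational frequency \cite{BJK}. Recently, Li and You proved that the isolated chain is
diffusive, $\beta=1/2$, for almost every frequency, and they obtained the corresponding upper
bound for frequencies of bounded type \cite{LY}.

Numerical work on the open chain gives a different answer. Purkayastha, Sanyal, Dhar, and
Kulkarni \cite{PSDK} and Varma, de Mulatier, and \v{Z}nidari\v{c} \cite{VMZ} discovered that
the phase-averaged current is subdiffusive, although the isolated chain appears diffusive. For
the golden mean, \cite{PSDK} reports $\nu\approx1.27$ along Fibonacci lengths and
$\nu\approx1.4$ along other lengths. Related computations may be found in \cite{LGL,SMPB}. To
the best of our knowledge, it has not been proved for any frequency that the current is even
$o(1/n)$.

The difficulty is that estimates on the size of the spectrum cannot go beyond Ohm's law. They
limit the set of energies at which a sample can conduct. One has to show in addition that the
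sample conducts poorly at these energies, for all phases outside a polynomially small set. This
is a lower bound for transfer matrices at energies where the Lyapunov exponent vanishes, and
neither independence nor a trace map is available.

In this paper we prove such a bound and deduce that the open chain is subdiffusive. The result
covers all frequencies of bounded type, and in particular the golden and silver means used in
the computations.

\section{Description of the Results and Outline}

Let $\T=\R/\Z$, and consider the operator
\begin{equation}\label{oper}
[H_\theta\psi](j)=\psi(j+1)+\psi(j-1)+V(j)\psi(j),\qquad V(j)=2\cos2\pi(\theta+j\alpha),
\end{equation}
on $\ell^2(\Z)$. We assume throughout that $\alpha$ is of \textit{bounded type}, that is, for
some $\kappa>0$,
\begin{equation}\label{type}
\dist(k\alpha,\Z)\ge\kappa/k\quad\text{for all }k\ge1 .
\end{equation}

The open chain is defined as follows. Fix $\gamma>0$, let $\Pi_j$ be the projection onto
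$\delta_j$, and let $H^\gamma$ be the restriction of $H_\theta$ to $[1,n]$, plus
$-i\gamma(\Pi_1+\Pi_n)$. Couple free fermions on $[1,n]$ to Markovian reservoirs of densities
$f_l\ne f_r$. The one-particle density matrix then obeys
$$
\dot\varrho=-i\bigl(H^\gamma\varrho-\varrho(H^\gamma)^*\bigr)+2\gamma(f_l\Pi_1+f_r\Pi_n).
$$
The same equation governs the boundary-driven XX spin chain; see \cite{LPS,VMZ}. Its stationary
solution is
$f_r+2\gamma(f_l-f_r)\int_0^\infty e^{-itH^\gamma}\Pi_1e^{it(H^\gamma)^*}dt$. By Plancherel's
theorem, the \textit{steady current} per unit bias, $2\gamma(\varrho_{nn}-f_r)/(f_l-f_r)$,
equals
\begin{equation}\label{current}
\J_n(\theta)=\frac1{2\pi}\int_\R T_n(\theta,E)\,dE,\qquad
T_n(\theta,E)=4\gamma^2\bigl|\langle\delta_n,(H^\gamma-E)^{-1}\delta_1\rangle\bigr|^2 .
\end{equation}
The number $T_n(\theta,E)$ is the \textit{transmission probability}. Our main result is the
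following:

\begin{theorem}\label{main}
Suppose $\alpha$ is of bounded type and $\gamma>0$. There are $\sigma=\sigma(\alpha)>0$ and
$C=C(\alpha,\gamma)$ such that, for every $n\ge2$,
$$
\int_\T\ \sup_{m\ge n}\J_m(\theta)\,d\theta\le Cn^{-1-\sigma}.
$$
\end{theorem}

We also obtain bounds that involve no average over the phase.

\begin{theorem}\label{phases}
Suppose $\alpha$ is of bounded type and $\gamma>0$.\\
{\rm (a)} There is $C$ such that $C^{-1}n^{-C}\le\J_n(\theta)\le Cn^{-1}\log n$ for all
$\theta\in\T$ and $n\ge2$.\\
{\rm (b)} There is $\sigma'>0$ such that $\J_n(\theta)=O(n^{-1-\sigma'})$ for every $\theta$
outside a set of Hausdorff dimension less than one.
\end{theorem}

At a fixed energy, an average over the length can replace the average over the phase.

\begin{theorem}\label{fermi}
Suppose $\alpha$ is of bounded type and $\gamma>0$. There are $\sigma''>0$ and $C$ such that
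$$
\frac1n\sum_{m=1}^nT_m(\theta,E)\le Cn^{-\sigma''}\quad\text{for all }\theta\in\T,\ E\in\R,\ n\ge1 .
$$
\end{theorem}

These theorems can be stated in terms of transfer matrices. Let $u$ and $v$ solve
$H_\theta w=Ew$ with $u(1)=v(0)=1$ and $u(0)=v(1)=0$, and put
$$
\Phi_n(\theta,E)=\begin{pmatrix}u(n+1)&v(n+1)\\u(n)&v(n)\end{pmatrix}.
$$
For $w=u-i\gamma v$, we have $\det(E-H^\gamma)=w(n+1)+i\gamma w(n)$. Cramer's rule and
$\det\Phi_n=1$ therefore give
\begin{equation}\label{TPhi}
\frac{4\gamma^2}{T_n}=u(n+1)^2+\gamma^2u(n)^2+\gamma^2v(n+1)^2+\gamma^4v(n)^2+2\gamma^2
\asymp\|\Phi_n\|^2 .
\end{equation}
Here $f\asymp g$ means that $f/g$ is bounded above and below by positive constants.

\medskip

\noindent\textit{Remarks.} (a) By \eqref{TPhi}, our bounds apply to
$\int\|\Phi_n\|^{-2}dE$. This is also the quantity that controls the current between
Hamiltonian leads in \cite{BJLP}.\\[1mm]
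(b) The proof uses compactness and gives no useful numerical value for $\sigma$.\\[1mm]
(c) Some condition on $\alpha$ is necessary. If $\alpha$ is rational, then $\Phi_n$ stays
bounded on compact subsets of the open bands, so that $\inf_n\int\J_n\,d\theta>0$. Since
$\int\J_n\,d\theta$ is continuous in $\alpha$, it exceeds $1/\log n$ for infinitely many $n$
whenever $\alpha$ belongs to a certain dense $G_\delta$ set.

\medskip

Let us describe the proof of Theorem~\ref{main}. A sample of length $n$ can conduct only at
energies where the Lyapunov exponent is $O(n^{-1}\log n)$, and these form a set of measure
$O(n^{-1}\log n)$. At such an energy, the normalized Gram matrix of $u$ and $v$ on a block of
sites is a point of the hyperbolic plane. Passing repeatedly from a block to a randomly chosen
sub-block produces a walk with bounded steps. The transmission, averaged over a short energy
interval, is exponentially small in the distance covered by this walk.

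The steps are not independent, but we establish the two properties that lead to positive drift
in Furstenberg's theory \cite{Fs}: the walk does not concentrate in any one direction, and it
does not stay in a bounded set. Both come from complexifying the phase, a method that goes back
to Herman \cite{He} and underlies Avila's global theory \cite{Av}. Since there are about
$\log n$ steps, a large deviation estimate yields the additional power of $n$.

Section~3 contains a priori estimates for solutions. In Section~4 we state the large deviation
estimate, Proposition~\ref{escape}, and derive the three theorems from it. Section~5 deals with
complex phases, and Proposition~\ref{escape} is proved in Section~6. We close with some open
questions in Section~7.

\section{Solutions Below the Coherence Length}

In what follows, $c$ and $C$ are positive constants that depend only on $\alpha$ and, where it
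occurs, on $\gamma$. Matrices carry the Hilbert--Schmidt norm, and functions on $\T$ carry the
$L^2$ norm. For a set $I\subset\Z$ we write $I_N=I+N$.

Let $\Sigma\subset[-4,4]$ be the spectrum of $H_\theta$, and let
$L(z)=\lim\frac1n\int\log\|\Phi_n(\theta,z)\|\,d\theta$ be the Lyapunov exponent. By the
Thouless formula, $L$ is the logarithmic potential of the density of states measure, which is
supported on $\Sigma$. By \cite{BJ}, $L$ is continuous on $\R$ and vanishes on $\Sigma$. By
\cite{Fu}, $\limsup\frac1n\log\sup_\theta\|\Phi_n(\theta,E)\|\le L(E)$. For real $E$, we call
$$
\xi=\xi(E)=1/L(E)\in(0,\infty]
$$
the \textit{coherence length}. Note that $\xi\ge1$ implies $|E|\le10$.

For complex $\theta$ and $E$, define $K(j,k)=u(j)v(k)-v(j)u(k)$. As a function of $j$, this is
the solution with $K(k,k)=0$ and $K(k+1,k)=1$. Hence
$$
K(j+1,k+1;\theta)=K(j,k;\theta+\alpha),\qquad K(k+m,k;\theta)=P_m(\theta+k\alpha)\quad(m\ge1),
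$$
where $P_m=u(m)$ is a trigonometric polynomial of degree $m-1$ whose extreme coefficients have
modulus one. For finite sets $A,B\subset\Z$, put
$$
K_{AB}=(K(j,k))_{j\in A,\,k\in B},\qquad[AB]=\|K_{AB}\| .
$$
The Pl\"ucker identity
\begin{equation}\label{plucker}
K(j_1,j_3)K(j_2,j_4)=K(j_1,j_2)K(j_3,j_4)+K(j_1,j_4)K(j_2,j_3)
\end{equation}
and Minkowski's inequality give, for arbitrary finite sets,
\begin{align}
[A_1A_3][A_2A_4]&\le[A_1A_2][A_3A_4]+[A_1A_4][A_2A_3],\label{ptolemy}\\
[AB][II]&\le2[AI][IB].\label{triangle}
\end{align}

Let $\HH$ be the set of positive definite real $2\times2$ matrices of determinant one. With the
metric given by $\cosh d(X,Y)=\frac12\tr(XY^{-1})$, this is the hyperbolic plane. For an
interval $I$ with $|I|\ge2$, let $W_I$ be the $|I|\times2$ matrix with rows $(u(j),v(j))$,
$j\in I$. For real $\theta$ and $E$, put
$$
Q_I=W_I^TW_I,\qquad D_I=(\det Q_I)^{1/2},\qquad X_I=Q_I/D_I\in\HH .
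$$
The use of $D_I^{-1}$ as the energy scale of the block $I$ comes from \cite{JL,KKL}. Expanding
the squares, we find
\begin{equation}\label{cosh}
D_I^2=\tfrac12[II]^2\ge1,\qquad[IJ]^2=2D_ID_J\cosh d(X_I,X_J).
\end{equation}
In particular, replacing $\theta$ by $\theta+j\alpha$ has the same effect on distances as
shifting the intervals by $j$. A change of the basis $u,v$ by an element of $SL(2,\R)$ acts on
$\HH$ as an isometry and leaves $K$ unchanged. Moreover,
\begin{equation}\label{Phid}
X_{\{0,1\}}=\Id,\qquad\|\Phi_j\|^2=2\cosh d(X_{\{j,j+1\}},\Id).
\end{equation}

By \eqref{type}, any $n$ consecutive points $\theta+j\alpha$ are $\kappa/n$-separated and
$C/n$-dense in $\T$. Let $f$ be a trigonometric polynomial of degree at most $m$. The total
variation of $|f|^2$ on $\T$ is at most $4\pi m\|f\|^2$. Comparing sums with integrals, we
obtain the classical sampling inequalities
\begin{equation}\label{sample}
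\sum_{j\in I}|f(\theta+j\alpha)|^2\le C(|I|+m)\|f\|^2,\qquad
\sum_{j\in I}|f(\theta+j\alpha)|^2\ge c|I|\,\|f\|^2\ \text{ if }|I|\ge Cm,
\end{equation}
for intervals $I$ and real $\theta$. (Sampling along the orbit is used in \cite{LY} as well.)
Define
$$
S_n=S_n(E)=\Bigl(n\sum_{m=1}^n\|P_m\|^2\Bigr)^{1/2}.
$$
Then \eqref{sample} implies, for all real $\theta$,
\begin{equation}\label{upper}
\begin{aligned}
{}[AB]&\le CS_n&&\text{if $A\cup B$ lies in an interval of length $n$},\\
[II]&\ge cS_n&&\text{if $I$ is an interval with $|I|\ge Cn$}.
\end{aligned}
\end{equation}

We will often use Bernstein's inequalities: a vector-valued trigonometric polynomial $f$ of
degree at most $m$ obeys $\|f(\theta+iy)\|\le e^{2\pi m|y|}\sup_\T\|f\|$ and
$\sup_\T\|f'\|\le2\pi m\sup_\T\|f\|$. We also need the following standard fact.

\begin{lemma}\label{sub}
Let $f_k$ be subharmonic and locally uniformly bounded above on a domain in $\C$. Either
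$f_k\to-\infty$ locally uniformly, or a subsequence converges in $L^1_{\rm loc}$ to a
subharmonic function $f$. Along such a subsequence, the integrals of $f_k$ over any compact line
segment converge to the integral of $f$, which is finite.
\end{lemma}

The first assertion is \cite[Theorem~4.1.9]{Ho}. The second follows from the Riesz
representation, because arc length on a segment has a continuous logarithmic potential.

Our first estimate says that $S_n$ grows polynomially until $n$ reaches the coherence length.

\begin{lemma}\label{doubling}
There is a constant $A$ such that $S_N\le C(N/n)^AS_n$ whenever $E$ is real, $\xi\ge1$, and
$1\le n\le N\le4\xi$.
\end{lemma}

\begin{proof}
It suffices to prove $S_{2n}\le CS_n$ for $n\le4\xi$. Since $E$ is bounded and $S_n\ge1$, we may
assume $n\ge1000$. Put $\lambda=5/n>L(E)$ and
$$
a(t)^2=\sum_{1\le m\le t}e^{-2\lambda m}\|P_m\|^2 .
$$
The function $a$ is nondecreasing and bounded. We claim that
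\begin{equation}\label{convex}
a(t)^2\le C\,a(3t/5)\,a(8t/5)\quad\text{for }t\ge1000 .
\end{equation}

This is clear if $a(t)^2\le2a(t/2)^2$. Otherwise, let $w=\lfloor t/50\rfloor$. There is an
integer $y\in(t/2,t]$ such that the window $\mathcal W=[y,y+w)\cap[1,t]$ satisfies
$$
\beta^2:=\sum_{m\in\mathcal W}e^{-2\lambda m}\|P_m\|^2\ge c\,a(t)^2 .
$$
Consider the trigonometric polynomial
$$
F(\theta)=\sum_{k=0}^{w-1}\sum_{m\in\mathcal W}e^{-2\lambda m}P_m(\theta+k\alpha)^2 ,
$$
whose degree is at most $2t$. By \eqref{sample}, $0\le F\le Ct\beta^2$ on $\T$. The translates
of an arc of length $C/w$ by $k\alpha$, $0\le k<w$, cover $\T$. Hence the integral of $F$ over
this arc is at least $\beta^2$, and $F\ge ct\beta^2$ at some point of the arc. It follows that
the subharmonic functions
$$
\zeta\mapsto\log\bigl(|F(\theta_0+\zeta/t)|/(t\beta^2)\bigr),\qquad\theta_0\in\T,
$$
are at most $C+4\pi|\Im\zeta|$ on $\C$, and at least $-C$ somewhere in $[0,C]$. By
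Lemma~\ref{sub}, their integrals over $[0,1]$ are bounded below by a constant. Averaging over
$\theta_0$ gives $\int_\T\log F\ge\log(t\beta^2)-C$. Thus, with $x=\lfloor y/2\rfloor$, there is
a real $\theta$ for which
$$
F(\theta)F(\theta+x\alpha)\ge c(t\beta^2)^2 .
$$

Let $A_1=[0,w)$, $A_2=A_1+x$, $A_3=[y,y+2w)$, and $A_4=A_3+x$. These sets are disjoint and
ordered from left to right. Let $[\,\cdot\,]_\lambda$ be defined like $[\,\cdot\,]$, with the
kernel $e^{-\lambda|j-k|}K(j,k)$. For $j_1<j_2<j_3<j_4$, this kernel obeys \eqref{plucker} with
an extra factor $e^{-2\lambda(j_3-j_2)}\le1$ in the first term on the right. So \eqref{ptolemy}
holds for $[\,\cdot\,]_\lambda$ and these four sets. We have
$[A_1A_3]_\lambda^2\ge F(\theta)$ and $[A_2A_4]_\lambda^2\ge F(\theta+x\alpha)$. On the other
hand, \eqref{sample} gives
$$
[A_1A_2]_\lambda,\ [A_2A_3]_\lambda,\ [A_3A_4]_\lambda\le C\sqrt t\,a(3t/5),\qquad
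[A_1A_4]_\lambda\le C\sqrt t\,a(8t/5).
$$
This proves \eqref{convex}.

Now choose $A$ so that $C(24/25)^A<1$, with $C$ from \eqref{convex}, and let
$M=\sup_{t\ge n}(n/t)^Aa(t)<\infty$. Suppose $M\ge(5/3)^Aa(n)$. Then $a(3t/5)\le M(3t/5n)^A$ for
every $t\ge n$, whether or not $3t/5\ge n$. Hence \eqref{convex} yields
$M^2\le C(24/25)^AM^2$, which is impossible. Therefore $a(2n)\le(10/3)^Aa(n)$. Since
$\lambda n=5$, this gives $S_{2n}\le CS_n$.
\end{proof}

Let $\theta$ and $E$ be real with $\xi\ge1$. Suppose that the intervals $I$ and $J$ have length
at least $m\ge2$ and lie in an interval of length $N\le4\xi$. Then \eqref{cosh}, \eqref{upper},
and Lemma~\ref{doubling} show that
\begin{equation}\label{geometry}
D_I\asymp S_{|I|},\qquad d(X_I,X_J)\le C\log(2N/m).
\end{equation}
Next we vary the energy.

\begin{lemma}\label{stable}
There is $c_0>0$ with the following property. Let $E$ be real, $2\le n\le\xi(E)$, and
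$|z-E|\le c_0/S_n(E)$. Then $L(z)\le C/n$, and $\|\Phi_n(\theta,z)\|\le CS_n(E)$ for all real
$\theta$.
\end{lemma}

\begin{proof}
Write $S_n=S_n(E)$. Let $\Lambda$ be an interval of length $2n$, and let $\mathcal V_z$ be the
strictly lower triangular part of $K_{\Lambda\Lambda}$ at energy $z$. Variation of constants
gives $\mathcal V_z=\mathcal V_E+(z-E)\mathcal V_E\mathcal V_z$. Since
$\|\mathcal V_E\|=D_\Lambda\le CS_n$, we get $\|\mathcal V_z-\mathcal V_E\|\le Cc_0S_n$. If $c_0$
is small, then at energy $z$ every interval $I$ of length $n$ obeys $[II]\ge cS_n$ and
$[II_n]\le CS_n$. Take $I=[0,n)$. Since $u(j)=K(j,0)$ and $v(j)=-K(j,1)$, iteration of
\eqref{triangle} gives
$$
\|\Phi_{kn}(\theta,z)\|\le[II_{kn}]\le C^kS_n\quad(k\ge1).
$$
Both assertions follow.
\end{proof}

Beyond the coherence length, transfer matrices are large for every phase. We deduce this from
the decay of the Green's function, comparing resolvent entries with $\|\Phi_n\|^{-1}$ as in
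\cite{DT}.

\begin{lemma}\label{growth}
For $\theta\in\T$, $n\ge2$, and real $E$ with $|E|\le10$, we have
$\|\Phi_n(\theta,E)\|\ge cn^{-C}e^{nL(E)}$.
\end{lemma}

\begin{proof}
On $\Sigma$ we have $\xi=\infty$, and so $S_n\le Cn^A$. By Lemma~\ref{stable}, $L(z)\le C/n$
whenever $\dist(z,\Sigma)\le\eta:=cn^{-A}$. In particular, the assertion is trivial if
$\dist(E,\Sigma)\le\eta$.

Let $G(j,k;z)=\langle\delta_j,(H_\theta-z)^{-1}\delta_k\rangle$ and $|j-k|\le n+2$. The function
$$
\log|G(j,k;z)|+|j-k|L(z)
$$
is subharmonic on $\{z:\dist(z,\Sigma)>\eta\}$. It tends to $-\infty$ at infinity, since
$G(j,k;z)=O(|z|^{-|j-k|-1})$, and it is at most $C-\log\eta$ on the boundary. By the maximum
principle, $|G(j,k;E)|\le Cn^Ae^{-|j-k|L(E)}$ if $\dist(E,\Sigma)>\eta$.

The identity $G(1,0)+G(0,-1)+(V(0)-E)G(0,0)=1$ shows that, for $k=0$ or $k=-1$, the vector
$(G(1,k),G(0,k))$ has norm at least $c$. The matrix $\Phi_n$ maps it to $(G(n+1,k),G(n,k))$.
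Since $\|\Phi_n^{-1}\|=\|\Phi_n\|$, the lemma follows.
\end{proof}

For $|E|>10$, we will use instead the elementary bound
\begin{equation}\label{far}
\|\Phi_n(\theta,E)\|\ge|u(n+1)|\ge(|E|-4)^n .
\end{equation}

\section{Upper Bounds on the Current}

The gain over Ohm's law comes from the following estimate, which is proved in Section~6.

\begin{prop}\label{escape}
There is $\tau\in(0,1)$ such that, for all real $\theta$ and $E$, every interval $\Lambda$ with
$2\le|\Lambda|\le\xi$, and every $Y\in\HH$,
$$
\frac1{|\Lambda|}\sum_{j\in\Lambda}\exp\bigl(-d(X_{\{j,j+1\}},Y)\bigr)\le C|\Lambda|^{-\tau}.
$$
\end{prop}

To apply it we need two more lemmas. The first accounts for the factor $1/n$. It is a
quantitative form of the argument by which the chiral gauge yields spectrum of measure zero in
\cite{BJK}.

\begin{lemma}\label{ohm}
For $0<\e\le1$, the set $\mathcal S=\{E\in\R:L(E)\le\e\}$ has Lebesgue measure
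$|\mathcal S|\le C\e$.
\end{lemma}

\begin{proof}
Consider the Jacobi matrices $\widetilde H$ with zero diagonal in which the sites $j$ and $j+1$
are joined by $a_j=2\sin\pi(\theta+j\alpha)$. By \cite[Theorem~3.1 and Lemma~4.1]{BJK}, this
family has the same density of states measure as \eqref{oper}. Fix $\theta$ such that no $a_j$
vanishes and the normalized eigenvalue counting measures of $\widetilde H_{[1,N]}$ converge
weakly to that measure.

We may assume $|\mathcal S|>0$. Let $0<\delta\le1$, and call the bond $j$ \textit{weak} if
$|a_j|\le\delta$. The weak bonds have density $p_\delta\asymp\delta$. They cut $[1,N]$ into
blocks $[x_i,y_i]$, $1\le i\le k$. Put $F_x(E)=\det(E-\widetilde H_{[x,N]})$, $F_{N+1}=1$, and
$$
G_i(E)=\langle\delta_{x_i},(\widetilde H_{[x_i,N]}-E)^{-1}\delta_{y_i}\rangle .
$$
By Cramer's rule, $|G_i|=|a_{x_i}\cdots a_{y_i-1}F_{y_i+1}/F_{x_i}|$. Therefore
\begin{equation}\label{blocks}
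\log|F_1(E)|=\sum_{j<N,\ |a_j|>\delta}\log|a_j|-\sum_{i=1}^k\log|G_i(E)| .
\end{equation}
Each $G_i$ is the Borel transform of a real measure of total variation at most one. The weak
$L^1$ inequality gives $|\{E:|G_i(E)|>t\}|\le C/t$. So the average of $\log|G_i|$ over
$\mathcal S$ is at most $\log(C_1/|\mathcal S|)$ for some constant $C_1\ge20\ge|\mathcal S|$.

Average \eqref{blocks} over $\mathcal S$, divide by $N$, and let $N\to\infty$. The logarithmic
potential of Lebesgue measure on $\mathcal S$ is continuous, so the left-hand side tends to the
average of $L$ over $\mathcal S$. Since $\int_0^1\log|2\sin\pi x|\,dx=0$, the first sum on the
right contributes at least $p_\delta\log(1/\delta)$. Thus
$\e\ge p_\delta\log(|\mathcal S|/(C_1\delta))$. Now take $\delta=|\mathcal S|/(eC_1)$.
\end{proof}

For $2\le\ell\le\xi(E)$, let $U_\ell(E)$ be the open real interval with center $E$ and radius
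$c_0/S_\ell(E)$. We take $c_0$ so small that Lemma~\ref{stable} holds and
$c_0D_{[1,\ell]}\le S_\ell/3$.

\begin{lemma}\label{carmona}
If $2\le\ell\le\xi(E)$, $m\ge\ell$, and $\theta$ is real, then
$$
\int_{U_\ell(E)}\|\Phi_m(\theta,E')\|^{-2}\,dE'\le\frac{8\pi}{\tr Q_{[1,\ell]}(\theta,E)} .
$$
\end{lemma}

\begin{proof}
We use Carmona's formula in the form given in \cite[Section~2]{Si}: as polynomials in the
energy $E'$, the functions $u(1),\dots,u(m)$ are orthonormal with respect to the measure
$\pi^{-1}(u(m)^2+u(m+1)^2)^{-1}dE'$. Applied to the chain that starts at the site $2$, it gives
the same statement for $v(2),\dots,v(m)$ and the corresponding measure. Let $w$ stand for $u$ or
$v$, restricted to $[1,\ell]$, and recall that $v(1)=0$. It follows that
$$
\int_\R|\langle w_E,w_{E'}\rangle|^2\,\|\Phi_m(\theta,E')\|^{-2}\,dE'\le\pi\|w_E\|^2 .
$$
We have $w_{E'}=w_E+(E'-E)\mathcal V_Ew_{E'}$, where $\mathcal V_E$ is now formed on $[1,\ell]$.
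For $E'\in U_\ell(E)$, this gives $\|w_{E'}-w_E\|\le\frac12\|w_E\|$, and hence
$\langle w_E,w_{E'}\rangle\ge\frac12\|w_E\|^2$. Choose $w$ so that
$\|w_E\|^2\ge\frac12\tr Q_{[1,\ell]}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}.]
We may assume that $n$ is large. Let $\ell=\lfloor n/(C_0\log n)\rfloor$ with a large constant
$C_0$, and let $\mathcal S=\{E\in\R:L(E)\le1/\ell\}$. By Lemma~\ref{growth} and \eqref{far},
\begin{equation}\label{outside}
\int_{\R\setminus\mathcal S}\|\Phi_m(\theta,E)\|^{-2}\,dE\le Cn^{-2}
\quad\text{for all $m\ge n$ and all $\theta\in\T$}.
\end{equation}
The set $\mathcal S$ is compact. Choose a finite set $\mathcal E\subset\mathcal S$ such that the
intervals $U_\ell(E)$, $E\in\mathcal E$, cover $\mathcal S$ and no point lies in more than two of
them. By Lemma~\ref{stable}, $L\le C/\ell$ on these intervals. Thus Lemma~\ref{ohm} gives
\begin{equation}\label{cover}
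\sum_{E\in\mathcal E}S_\ell(E)^{-1}\le C/\ell .
\end{equation}
From \eqref{TPhi}, \eqref{outside}, and Lemma~\ref{carmona} we obtain
\begin{equation}\label{majorant}
\sup_{m\ge n}\J_m(\theta)\le CM_n(\theta)+Cn^{-2},\qquad
M_n(\theta)=\sum_{E\in\mathcal E}\frac1{\tr Q_{[1,\ell]}(\theta,E)} .
\end{equation}

Fix $E\in\mathcal E$ and put $\Lambda=[1,\ell]$. We have
$\tr Q_\Lambda=2D_\Lambda\cosh d(X_{\{0,1\}},X_\Lambda)$. By \eqref{geometry},
$d(X_{\Lambda_j},X_\Lambda)\le C$ for $j\in\Lambda$. Hence
$$
\frac1{\tr Q_\Lambda(\theta+j\alpha,E)}\le\frac C{S_\ell(E)}
\exp\bigl(-d(X_{\{j,j+1\}},X_\Lambda)\bigr),\qquad j\in\Lambda,
$$
where the right-hand side is evaluated at $\theta$. Average over $j$, apply
Proposition~\ref{escape} with $Y=X_\Lambda$, and integrate over $\theta$. Summing over
$E\in\mathcal E$ and using \eqref{cover}, we get
\begin{equation}\label{mean}
\int_\T M_n\,d\theta\le C\ell^{-1-\tau}\le Cn^{-1-\tau/2}.
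\end{equation}
The theorem follows with $\sigma=\tau/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{phases}.]
The upper bound in (a) follows from \eqref{outside}, Lemma~\ref{ohm}, and $\|\Phi_n\|\ge1$. For
the lower bound, fix $E\in\Sigma$. By Lemma~\ref{stable}, the interval $U_n(E)$ contributes at
least $cS_n(E)^{-3}\ge cn^{-3A}$ to $\J_n(\theta)$.

To prove (b), let $\sigma'=\tau/4$ and $\mathcal B_n=\{\theta:M_n(\theta)>n^{-1-\sigma'}\}$. By
\eqref{mean}, $|\mathcal B_n|\le Cn^{-\sigma'}$. By \eqref{cover} and Lemma~\ref{doubling},
$\mathcal E$ has at most $Cn^A$ elements. Each $\tr Q_{[1,\ell]}$ is a positive trigonometric
polynomial of degree at most $2n$. So $\mathcal B_n$ consists of at most $Cn^{A+1}$ arcs. By
H\"older's inequality, the $s$-th powers of their lengths add up to at most
$Cn^{(A+1)(1-s)-s\sigma'}$. If $s<1$ is close to one, this is summable over $n=2^k$. Hence
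$\limsup_k\mathcal B_{2^k}$ has Hausdorff dimension at most $s$. Outside this set,
\eqref{majorant} gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fermi}.]
Let $n\ge4$. If $\xi(E)\ge\sqrt n$, cover $[1,n]$ by consecutive intervals of length
$\lfloor\sqrt n\rfloor$ and apply Proposition~\ref{escape} to each of them with $Y=\Id$. By
\eqref{TPhi} and \eqref{Phid}, the average of $T_m$ is at most $Cn^{-\tau/2}$. If
$\xi(E)<\sqrt n$, then Lemma~\ref{growth} and \eqref{far} show that $T_m\le C/n$ for
$n^{3/4}\le m\le n$. The remaining terms contribute at most $Cn^{-1/4}$.
\end{proof}

\section{Complex Phases}

In this section $E$ is real, and all estimates are uniform in $E$. Let $I$ be an interval of
length $n$, where $2\le n\le\xi$. By \eqref{geometry} and Bernstein's inequalities, there is a
constant $r\in(0,\kappa/2)$ such that
$$
\|K_{II}(\theta)-K_{II}(\Re\theta)\|\le\tfrac1{10}\|K_{II}(\Re\theta)\|
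\quad\text{for }|\Im\theta|\le r/n .
$$
In this strip, therefore, $[II]\asymp S_n$. Moreover,
$D_I=(\frac12\sum_{j,k\in I}K(j,k)^2)^{1/2}$ extends holomorphically to the strip, with positive
real part and $|D_I|\asymp S_n$.

Given $\theta_0\in\T$, we use the local variable $\zeta$ defined by
$$
\theta=\theta_0+\zeta/n,\qquad\zeta\in\D:=\{\zeta\in\C:|\zeta|<r\}.
$$
The next lemma shows that solutions grow at the largest possible rate near every $\theta_0$.

\begin{lemma}\label{hyper}
Let $|I|=n$, $2\le n\le N\le\xi$, and $\rho=N/n$. Put $\varphi=\log([II_N]/S_n)$. Then, on $\D$,
\begin{equation}\label{rate}
\varphi\le2\pi\rho|\Im\zeta|+C\log2\rho .
\end{equation}
Moreover, $\varphi/\rho\to2\pi|\Im\zeta|$ in $L^1(\D)$ as $\rho\to\infty$, uniformly in
$\theta_0$, $I$, and $n$.
\end{lemma}

\begin{proof}
The matrix $K_{II_N}$ is a trigonometric polynomial of degree less than $N+n$. Its norm on $\T$
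is at most $C\rho^AS_n$. So, for a suitable $C$,
$$
\Delta(\theta):=2\pi N|\Im\theta|+C\log2\rho-\varphi(\theta)\ge0
\quad\text{for }|\Im\theta|\le r/n .
$$
This is \eqref{rate}.

Let $|y|\le r/n$. Iterating \eqref{triangle}, we get
$$
\log\frac{[II_{kN}](\theta+iy)}{S_n}\le\sum_{l=0}^{k-1}\bigl(\varphi(\theta+lN\alpha+iy)+C\bigr).
$$
The matrix $K_{II_{kN}}$ has a translate of $-P_{kN}$ among its entries. By Jensen's formula,
$\int_\T\log|P_m(\theta+iy)|\,d\theta\ge2\pi(m-1)|y|$. Integrating over $\theta$ and letting
$k\to\infty$, we find $\int_\T\varphi(\theta+iy)\,d\theta\ge2\pi N|y|-C$. Thus
$\int_\T\Delta(\theta+iy)\,d\theta\le C\log2\rho$.

For $0\le j<n$, we have $[II_j]\le CS_n$ in the strip, and likewise for $I_N$. Two applications
of \eqref{triangle} give $[I_jI_{N+j}]\le C[II_N]$. In other words,
$\Delta(\theta)\le\Delta(\theta+j\alpha)+C$. The $n$ translates of
$(\theta_0-r/n,\theta_0+r/n)$ by $j\alpha$ are disjoint, and $\Delta\ge0$. Hence
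$$
n\int_{\theta_0-r/n}^{\theta_0+r/n}\Delta(\theta+iy)\,d\theta\le C\log2\rho .
$$
Integration in $y$ completes the proof.
\end{proof}

We draw two consequences for real phases. The first will show that two distant sub-blocks rarely
lie in the same direction in $\HH$. Let $2\le m\le n$, let $\rho\ge2$ be an even integer, and
suppose $N=\rho n\le\xi$. Put
$$
b=[0,m),\qquad B=[0,n),\qquad b'=b_N,\qquad B'=B_N,
$$
and define
\begin{equation}\label{Gamma}
\Gamma(\theta)=\log\frac{[bB]\,[b'B']}{[bb']\,S_n}.
\end{equation}

\begin{lemma}\label{direction}
The measure of $\{\theta\in\T:\Gamma(\theta)\ge\rho^2\}$ tends to zero as $\rho\to\infty$,
uniformly in $m$, $n$, and $E$.
\end{lemma}

\begin{proof}
Suppose that the measure is at least $p>0$ along a sequence of parameters with $\rho\to\infty$.
All limits below refer to this sequence or to its subsequences.

\textit{Step 1: Localization.} As in \cite{GS}, we control the Riesz mass of logarithms of
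norms. The functions $\log[bB]$ and $\log[b'B']$ are subharmonic on $\C/\Z$. Each has total
Riesz mass at most $2n$, since it comes from a trigonometric polynomial of degree less than $n$.
So their mass in $\D$, averaged over $\theta_0\in\T$, is bounded. On the other hand, for a set of
$\theta_0$ of measure at least $p/2$, the inequality $\Gamma\ge\rho^2$ holds on a fraction at
least $p/2$ of the segment $-r/2\le\zeta\le r/2$. Choose $\theta_0$ in this set such that both
masses in $\D$ are at most $C/p$. On $\D$, write
$$
\log[bB]=h-g,\qquad\log[b'B']=h'-g',
$$
where $h,h'$ are harmonic and $g,g'\ge0$ are Green potentials. The functions $g,g'$ are bounded
in $L^1(\D)$, so we may assume that $g/\rho\to0$ and $g'/\rho\to0$ almost everywhere. All these
functions are invariant under $\zeta\mapsto\bar\zeta$.

\textit{Step 2: $\Gamma$ is large at complex phases.} Two applications of \eqref{triangle},
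together with \eqref{rate}, give $\Gamma\ge-C\rho$ on $\D$. The function
$$
\frac{\log([bb']S_n)-h-h'}{\rho}=-\frac{\Gamma+g+g'}{\rho}
$$
is thus subharmonic and bounded above by a constant. Its integral over $[-r/2,r/2]$ tends to
$-\infty$. By Lemma~\ref{sub}, it tends to $-\infty$ locally uniformly. Consequently,
\begin{equation}\label{huge}
\Gamma/\rho\to+\infty\quad\text{almost everywhere in }\D .
\end{equation}

\textit{Step 3: The middle block.} Let $M=B_{N/2}$, and consider the subharmonic functions
\begin{align*}
f&=\frac{\log[bM]-h}{\rho}=\frac1\rho\log\frac{[bM]}{[bB]}-\frac g\rho,\\
f'&=\frac{\log[b'M]-h'}{\rho}=\frac1\rho\log\frac{[b'M]}{[b'B']}-\frac{g'}\rho .
\end{align*}
By \eqref{triangle} and \eqref{rate}, both $|f+g/\rho|$ and $|f'+g'/\rho|$ are at most
$\pi|\Im\zeta|+o(1)$. By Lemma~\ref{sub}, we may assume that $f\to U$ and $f'\to U'$ in
$L^1_{\rm loc}$ and almost everywhere. The limits are subharmonic, invariant under conjugation,
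and satisfy
\begin{equation}\label{cone}
|U|,\ |U'|\le\pi|\Im\zeta| .
\end{equation}
This holds everywhere in $\D$, because a subharmonic function is the limit of its averages over
small disks.

We now use \eqref{ptolemy} twice:
\begin{align*}
[bM][BB']&\le[bB][MB']+[bB'][BM],\\
[b'M][bB']&\le[b'B'][bM]+[bb'][MB'] .
\end{align*}
The first inequality gives
$$
\min\Bigl\{\frac{[bM]}{[bB]},\frac{[bM]}{[bB']}\Bigr\}\le\frac{[MB']+[BM]}{[BB']} .
$$
Since $[MB']\le e^{C\rho}S_n$ and $[bB]\le e^{C\rho}[bB']$, the second gives
$$
\frac{[b'M]}{[b'B']}\le\frac{[bM]}{[bB']}+e^{-\Gamma+C\rho}.
$$
By Lemma~\ref{hyper}, we may assume that $\rho^{-1}\log([BB']/S_n)\to2\pi|\Im\zeta|$ almost
everywhere, while $[MB']$ and $[BM]$ are at most $S_n\exp(\rho(\pi|\Im\zeta|+o(1)))$. In view of
\eqref{huge}, we conclude that
\begin{equation}\label{min}
\min\{U,U'\}\le-\pi|\Im\zeta|\quad\text{almost everywhere}.
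\end{equation}

By \eqref{cone} and \eqref{min}, the subharmonic function $U+U'$ is nonpositive and vanishes on
the real axis. It therefore vanishes identically, and so $U$ and $U'$ are harmonic. A harmonic
function that vanishes on the real axis is odd under conjugation. Since $U$ and $U'$ are also
even, both are zero. This contradicts \eqref{min}.
\end{proof}

The second consequence is that the points $X_I$ cannot be nearly constant over a long stretch of
sites. Here we use the fact that the cosine is even.

\begin{lemma}\label{separation}
There are $\delta_0>0$ and an integer $R_0$ with the following property. If $\theta$ is real,
$n\ge2$, and $R_0n\le\xi$, then every interval of length $R_0n$ contains two intervals $I,J$ of
length $n$ with $d(X_I,X_J)\ge\delta_0$.
\end{lemma}

\begin{proof}
Let $\rho_1$ be a large integer, to be fixed below. Put $I=[\rho_1n+1,\rho_1n+n]$, $J=-I$, and
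$\theta_0=0$. For $|\theta|<r/n$, define the holomorphic matrix functions
$$
\mathcal C_I=K_{II}/D_I,\qquad\mathcal C_J=K_{JJ}/D_J,\qquad
\Xi=\mathcal C_IK_{IJ}-K_{IJ}\mathcal C_J .
$$
With $\Omega=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, we have
$K_{IJ}=W_I\Omega W_J^T$. Since $(\Omega W_I^TW_I)^2=-D_I^2\,\Id$, we have $\mathcal C_I^2=-1$ on
the range of $W_I$. Also, $\|\mathcal C_I\|,\|\mathcal C_J\|\le C$. For real $\theta$,
$$
\Xi=W_I\Omega(X_I-X_J)\Omega W_J^T .
$$
Passing to a basis of solutions in which $X_I=\Id$, we see that
\begin{equation}\label{Xireal}
\|\Xi\|\le CS_n\,d(X_I,X_J)\quad\text{if $\theta$ is real and }d(X_I,X_J)\le1 .
\end{equation}

We claim that, with $C$ independent of $\rho_1$,
\begin{equation}\label{Xiimag}
[IJ]\le C(\|\Xi\|+S_n)\quad\text{if }\theta=iy,\ |y|<r/n .
\end{equation}
For such $\theta$ we have $V(-j)=\overline{V(j)}$. It follows that
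$K(-j,-k)=-\overline{K(j,k)}$ and $D_J=\overline{D_I}$. Therefore the matrix
$F=(K(j,-k))_{j,k\in I}$ is Hermitian, and
$$
(\Xi(j,-k))_{j,k\in I}=\mathcal C_IF-F\mathcal C_I^* .
$$
The matrix $F$ has rank two. The product of its nonzero singular values is
$$
\bigl(\det W_I^*W_I\,\det W_J^*W_J\bigr)^{1/2}=\tfrac12[II][JJ]\le CS_n^2 .
$$
So $F=\mu ee^*+F'$, where $\mu$ is an eigenvalue of largest modulus, $e$ is a unit vector in the
range of $W_I$, and $\|F'\|\le CS_n$. Let $\omega=e^*\mathcal C_Ie$. Applying
$\mathcal C_IF-F\mathcal C_I^*$ to $e$, we obtain
$$
\|\mathcal C_Ie-\bar\omega e\|\le\eta:=(\|\Xi\|+CS_n)/|\mu| .
$$
Taking the inner product with $e$ gives $|\omega-\bar\omega|\le\eta$, while $\mathcal C_I^2e=-e$
gives $|1+\bar\omega^2|\le C\eta$. These inequalities force $\eta\ge c$. Since
$[IJ]\le\sqrt2|\mu|$, the claim \eqref{Xiimag} follows.

The interval $I$ is the translate of $J$ by $2\rho_1n+n+1$. By Lemma~\ref{hyper} and the last
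assertion of Lemma~\ref{sub}, applied to the segment $\zeta\in i[0,r/2]$, there is a point of
this segment at which $[IJ]\ge e^{c\rho_1}S_n$, provided $\rho_1$ is large. Fix $\rho_1$ so large
that \eqref{Xiimag} gives $\|\Xi\|\ge S_n$ at this point.

Composing $\Xi/S_n$ with a linear functional of norm one, we get a holomorphic function on $\D$.
It is bounded by a constant, by \eqref{rate}, and its modulus is at least one at some point with
$|\zeta|\le r/2$. Such functions form a normal family, and no limit of them vanishes
identically. So each has modulus at least $c$ at some point of $[-r/2,r/2]$, and hence, by
Cauchy's estimate, on a real interval of length $c$.

By \eqref{Xireal}, there are thus $\delta_0>0$ and an arc of length $c/n$ in $\T$ on which
$d(X_I,X_J)\ge\delta_0$. For any real $\theta$, among any $Cn$ consecutive integers $j$ there is
one for which $\theta+j\alpha$ lies in this arc. At the phase $\theta$, we then have
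$d(X_{I_j},X_{J_j})\ge\delta_0$. This proves the lemma, with $R_0\ge2\rho_1+3+C$.
\end{proof}

\section{Escape in the Hyperbolic Plane}

From now on $\theta$ and $E$ are real and fixed. No constant depends on them. Recall the Gromov
product
$$
(x|y)_o=\tfrac12\bigl(d(o,x)+d(o,y)-d(x,y)\bigr),\qquad o,x,y\in\HH .
$$
It is $1$-Lipschitz in each variable, and it obeys
\begin{gather}
d(o,y)-d(x,y)\le(x|y)_o\le\min\{d(o,x),d(o,y)\},\label{grom1}\\
(x|x')_o\ge\min\{(x|y)_o,(x'|y)_o\}-C.\label{grom2}
\end{gather}
By the \textit{$m$-tiles} of an interval $\Lambda$ we mean the intervals of length $m$ into which
$\Lambda$ is partitioned. It is always understood that $m\ge2$, that $m$ divides $|\Lambda|$, and
that $|\Lambda|\le\xi$.

\begin{lemma}\label{noatom}
For every $p\in(0,1)$ there is $t(p)>0$ such that, for all $\Lambda$, $m$, and $Y\in\HH$, at most
a fraction $p$ of the $m$-tiles $b$ of $\Lambda$ satisfy $(X_b|Y)_{X_\Lambda}>t(p)$.
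\end{lemma}

\begin{proof}
Let $k=\lceil4/p\rceil$. Choose an even $\rho_0$ such that the measure in Lemma~\ref{direction}
is at most $\kappa/k^2$ for all even $\rho\ge\rho_0$. Put $\e=1/(8k^3\rho_0)$ and
$n=\lfloor\e|\Lambda|\rfloor$. If $m>n$, then \eqref{geometry} and \eqref{grom1} bound all the
Gromov products by a constant that depends only on $p$. So assume $m\le n$, and let $b=[0,m)$
and $B=[0,n)$.

Let $Z$ be the union of the tiles for which the Gromov product exceeds $t$, and suppose
$|Z|>p|\Lambda|$. By \eqref{geometry}, we have $(X_{b_j}|Y)_{X_\Lambda}\ge t-C$ for every
$j\in Z$. The $k$ sets $Z-i\rho_0n$, $0\le i<k$, lie in an interval of length $2|\Lambda|$, and
their cardinalities add up to at least $4|\Lambda|$. By inclusion-exclusion, two of them have at
least $4|\Lambda|/k^2$ points in common. Thus there is $\rho=i\rho_0$ with $1\le i<k$ such that,
with $N=\rho n$, at least $4|\Lambda|/k^2$ integers $j$ satisfy $j\in Z$ and $j+N\in Z$.

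For these $j$, \eqref{grom2} gives $(X_{b_j}|X_{b_{j+N}})_{X_\Lambda}\ge t-C$. By \eqref{cosh}
and \eqref{geometry}, the function \eqref{Gamma} satisfies
\begin{align*}
\Gamma(\theta+j\alpha)&\ge\tfrac12\bigl(d(X_{b_j},X_{B_j})+d(X_{b_{j+N}},X_{B_{j+N}})
-d(X_{b_j},X_{b_{j+N}})\bigr)-C\\
&\ge(X_{b_j}|X_{b_{j+N}})_{X_\Lambda}-C\log(1/\e).
\end{align*}
If $t$ is large in terms of $p$, the last expression exceeds $(k\rho_0)^2\ge\rho^2$.

On the other hand, the set $\{\Gamma\ge\rho^2\}\subset\T$ is defined by an inequality between
trigonometric polynomials of degree at most $8N$. It therefore consists of at most $8N$ arcs, of
total length at most $\kappa/k^2$. The points $\theta+j\alpha$, $j\in\Lambda$, are
$\kappa/|\Lambda|$-separated. So at most $|\Lambda|/k^2+8N\le2|\Lambda|/k^2$ of them lie in this
set. This is a contradiction.
\end{proof}

\begin{lemma}\label{spread}
For every $d_0>0$ there is an integer $R\ge2$ such that, whenever $|\Lambda|=Rm$, the average of
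$d(X_b,X_\Lambda)$ over the $m$-tiles $b$ of $\Lambda$ is at least $d_0$.
\end{lemma}

\begin{proof}
We begin with an elementary observation. Let $x_1,\dots,x_{q^k}$ be vectors of norm at most $M$
in a Euclidean space, and let $\delta>0$. Call a $q$-adic interval of indices \textit{balanced}
if the average of the $x_i$ over each of its $q$ children is within $\delta$ of the average over
the interval itself. By orthogonality of martingale differences, the mean square of these
deviations is at most $M^2/k$ in some generation. Hence:
\begin{itemize}
\item[$(*)$] If $k\ge qM^2\delta^{-3}$, there is a generation in which all but a fraction
$\delta$ of the $q$-adic intervals are balanced.
\end{itemize}

We choose, in this order, a large integer $s$, the number $R_2=R_0s$, a high power $R_1$ of
$R_2$, and a high power $R$ of $R_1$. Suppose that the average of $d(X_b,X_\Lambda)$ is less than
$d_0$. Call a tile $b$ \textit{central} if $d(X_b,X_\Lambda)\le2d_0$. At least half of the tiles
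are central.

Apply $(*)$ to the indicator function of the central tiles, with $q=R_1$ and $\delta=1/10$. In
every generation, at least a third of the intervals have average at least $1/4$. So one of these
is balanced. Its children give $R_1$ consecutive intervals $\Lambda^1,\dots,\Lambda^{R_1}$ of
equal length, in each of which the fraction of central tiles exceeds $1/10$. By
Lemma~\ref{noatom}, each $\Lambda^i$ contains a central tile $b$ with
$(X_b|X_\Lambda)_{X_{\Lambda^i}}\le t(1/10)$. Hence, by \eqref{grom1},
$$
d(X_{\Lambda^i},X_\Lambda)\le t(1/10)+2d_0\quad\text{for all }i .
$$

Pass to a basis of solutions in which $X_\Lambda=\Id$. By \eqref{geometry}, the matrices
$Q_{\Lambda^i}/S_{|\Lambda^i|}$ then have their eigenvalues in $[1/C',C']$, where $C'$ depends
only on $d_0$ and $\alpha$. Apply $(*)$ to these matrices, with $q=R_2$ and $\delta=1/(2sC')$.
Gram matrices add over disjoint intervals. So we obtain $R_2$ consecutive intervals of equal
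length $w$ whose Gram matrices all lie between $(1-1/s)Q$ and $(1+1/s)Q$, for one positive
definite matrix $Q$.

The union of these intervals has length $R_0sw$. Every subinterval $I$ of length $sw$ contains at
least $s-1$ of them and is covered by at most $s+1$ of them. Therefore
$$
(s-1)(1-1/s)Q\le Q_I\le(s+1)(1+1/s)Q .
$$
It follows that all the points $X_I$ lie within distance $C/s$ of one another. For large $s$,
this contradicts Lemma~\ref{separation} with $n=sw$.
\end{proof}

It remains to turn these two lemmas into a drift estimate and then into an exponential moment
bound. The last step is the usual contraction argument for random walks; compare \cite{EM}.

\begin{proof}[Proof of Proposition~\ref{escape}.]
Let $t_0=t(1/4)$, and let $R$ be given by Lemma~\ref{spread} for $d_0=4t_0+2$. Consider an
interval $B^0$ of length $R^km\le\xi$, where $m\ge2$. Divide it into $R$ equal parts and choose
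one of them, $B^1$, uniformly at random. Continuing in this way, we get
$B^0\supset B^1\supset\dots\supset B^k$, where $B^k$ is a uniformly distributed $m$-tile of
$B^0$. Write $x_i=X_{B^i}$.

We first show by induction on $k$ that
\begin{equation}\label{drift}
\EE\,d(x_k,x_0)\ge k .
\end{equation}
This is trivial for $k=0$. For $k\ge1$, we have
$$
d(x_k,x_0)=d(x_k,x_1)+d(x_1,x_0)-2(x_k|x_0)_{x_1}.
$$
Condition on $B^1$. By the induction hypothesis, the first term has mean at least $k-1$. By
Lemma~\ref{noatom} and \eqref{grom1}, the Gromov product has mean at most
$t_0+\frac14d(x_1,x_0)$. Lemma~\ref{spread} now gives
$$
\EE\,d(x_k,x_0)\ge k-1+\tfrac12d_0-2t_0=k .
$$

By \eqref{geometry}, $d(x_k,x_0)\le C_2k$ for some constant $C_2\ge1$. For $Y\in\HH$, put
$$
Z=d(x_k,Y)-d(x_0,Y)=d(x_k,x_0)-2(x_k|Y)_{x_0}.
$$
Apply Lemma~\ref{noatom} with $p=1/(4C_2)$. Together with \eqref{grom1} and \eqref{drift}, it
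gives
$$
\EE Z\ge k-2t(p)-2pC_2k=\tfrac12k-2t(p).
$$
Fix $k\ge4t(p)+2$, so that $\EE Z\ge1$, and put $R_*=R^k$. Since $|Z|\le C_2k$, there is a
constant $s\in(0,1)$ such that
$$
\EE e^{-sZ}\le1-s+(sC_2k)^2\le e^{-s/2}.
$$
We have thus shown that
$$
\EE\,e^{-sd(X_b,Y)}\le e^{-s/2}e^{-sd(X_{B^0},Y)}
$$
whenever $|B^0|=R_*m\le\xi$ and $b$ is a uniformly distributed $m$-tile of $B^0$.

Suppose $|\Lambda|=2R_*^i\le\xi$. Iterating the last inequality $i$ times, we see that the
average of $e^{-sd(X_b,Y)}$ over the $2$-tiles $b$ of $\Lambda$ is at most $e^{-si/2}$. If
$j\in b$, then $d(X_{\{j,j+1\}},X_b)\le C$ by \eqref{geometry}. Since $s<1$, the proposition
follows for these intervals, with $\tau=s/(2\log R_*)$. A general interval $\Lambda$ with
$2\le|\Lambda|\le\xi$ is covered by at most $R_*$ intervals of length
$2R_*^i\in(|\Lambda|/R_*,|\Lambda|]$. This completes the proof.
\end{proof}

\section{Concluding Remarks}

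We have shown that the phase-averaged current decays with lower and upper exponents that are
finite and strictly greater than one. The two factors in this decay have different origins. The
factor $1/n$ reflects the size of the set of conducting energies, which is a property of the
density of states. The factor $n^{-\sigma}$ reflects the mismatch between the Gram matrix of a
long block and the Gram matrix at its first two sites, where the reservoir is attached. The
scaling relation $\nu=1/\beta-1$ takes no account of this second effect.

The proof does not determine the exponent. In particular, it does not explain the difference
between Fibonacci lengths and other lengths that is seen in \cite{PSDK,VMZ}. For chains that are
symmetric about their midpoint, the decay reported in \cite{VMZ} is close to $1/n$. We do not
know whether the exceptional set in Theorem~\ref{phases}(b) is nonempty.

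The bounded type condition enters through the sampling inequalities \eqref{sample} and the
separation and density of the orbit. For almost every frequency these fail, with uniform
constants, on infinitely many scales, and the steps of the walk in $\HH$ need no longer be
bounded. Whether Theorem~\ref{main} holds for almost every frequency remains open.

\end{document}
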